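\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,esint,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\mres}{\llcorner}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\title{Uniform regularity of phase-field cracks in linear elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an epsilon-regularity theorem for minimizers of the Ambrosio--Tortorelli approximation of the Griffith energy. It holds in any dimension, with constants independent of the internal length $\eps$. It follows that near almost every point of the limit crack, the damaged zone is a single layer of thickness $O(\eps)$ whose mid-surface converges in $C^1$. The main tool is a method of Labourie and Lemenant, which measures the holes of a crack by slicing in directions that see the jump.
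\end{abstract}

\tableofcontents

\section{Introduction}

Following {\sc Bourdin}, {\sc Francfort} and {\sc Marigo} \cite{BFM}, brittle fracture is commonly computed by replacing the Griffith energy $\int_{\Omega\setminus K}Q(e(u))\,dx+\HH^{N-1}(K)$ with the functional of {\sc Ambrosio} and {\sc Tortorelli} \cite{AT},
\begin{equation}\label{eq_AT}
F(u,v)=\int_\Omega (v^2+\eta)\,Q(e(u))+\eps|\nabla v|^2+\frac{(1-v)^2}{4\eps}\,dx .
\end{equation}
Here $u:\Omega\subset\R^N\to\R^N$ is a displacement, $e(u)$ its symmetric gradient, $Q$ a positive definite quadratic form and $v:\Omega\to[0,1]$ the phase field. The parameters are the internal length $\eps$ and the residual stiffness $\eta\ll\eps$. The computed crack is the damaged zone $\{v<\vartheta\}$, for some threshold $\vartheta\in(0,1)$.

The model is justified by $\Gamma$-convergence \cite{Ch,Iu,CC}. This controls displacements and energies, but not the shape of the damaged zone. It allows that zone to oscillate, to fork or to have gaps at any scale between $\eps$ and $1$. The problem we address is whether the damaged zone of a minimizer is regular uniformly in $\eps$.

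For the Allen--Cahn equation, the corresponding theory is due to {\sc Caffarelli} and {\sc C\'ordoba} \cite{CaCo1,CaCo2} and {\sc Savin} \cite{Savin}; see also {\sc Wang} \cite{Wang}. For the scalar version of \eqref{eq_AT}, limits of critical points are studied in \cite{BMR,BRR}. We know of no uniform improvement of flatness for \eqref{eq_AT}, even in the scalar case.

For sharp cracks, partial regularity in the scalar case goes back to {\sc David} \cite{David} and {\sc Ambrosio}, {\sc Fusco} and {\sc Pallara} \cite{AFP}. In elasticity there is no coarea formula, and the first variation involves the full gradient of $u$. Regularity has been obtained in the plane \cite{BIL,FLS1,FLS2} and, in higher dimensions, for cracks assumed to separate \cite{LLsep}. Uniform rectifiability holds in every dimension \cite{Lab}. These results do not apply to \eqref{eq_AT}, where $u$ has no jump and the body is never separated. The term $\eta Q(e(u))$ is a further obstacle: no bound on $|u|$ is available, so a piece of the body cannot be cut out at a cost proportional to its perimeter.

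Our main result is the epsilon-regularity Theorem \ref{thm_eps}. It has the following consequence, where $D_k$ is the damaged zone of $v_k$ and $\varphi_\rho$ is a standard radial mollifier on $\R^{N-1}$. The definitions are in Section \ref{definitions}.

\begin{theorem}[Convergence of the damaged zones]\label{thm_conv}
Let $N\geq2$, $\sigma\in(0,1]$ and $\vartheta\in(0,1)$. There are $\gamma>0$ and $C\geq1$, depending only on $N$, $Q$, $\sigma$, $\vartheta$, with the following property. Let $(u_k,v_k)$ be minimizers in $\Omega$ with bounded energy and parameters $\eps_k\to0$, $0<\eta_k\leq\eps_k^{1+\sigma}$. Assume that $u_k\to u$ locally in measure.

Along a subsequence, $D_k$ converges in local Hausdorff distance to a set $K$ which agrees with the jump set of $u$ up to an $\HH^{N-1}$-null set. Outside a relatively closed $\HH^{N-1}$-null set, $K$ is covered by open cylinders. In each of them, in suitable coordinates, $K$ is the graph of a $C^{1,\gamma}$ function $f$, and for large $k$ there are $1$-Lipschitz functions $f_k$ such that:
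\begin{enumerate}[label=(\roman*)]
\item $D_k\subset\{|x_N-f_k(x')|\leq C\eps_k\}$, and every point of the graph of $f_k$ is within $C\eps_k$ of $D_k$;
\item if $\rho_k\to0$ and $\rho_k/\eps_k\to\infty$, then $f_k*\varphi_{\rho_k}\to f$ in $C^1$;
\item if $\rho_k=\eps_k^s$ with $0<s<1$, then $f_k*\varphi_{\rho_k}$ is bounded in $C^{1,\gamma'}$, where $\gamma'=\gamma\min(1,(1-s)/s)$.
\end{enumerate}
\end{theorem}

The order $\eps_k$ in (i) is the width of the one-dimensional profile. No topological assumption is made. As in the large-scale regularity theory of {\sc Avellaneda} and {\sc Lin} \cite{AL}, the estimates stop at the microscopic scale: we do not describe $v_k$ inside the layer. We also do not treat residual stiffnesses that are only $o(\eps)$.

Let us outline the proof. In their work on uniform concentration, {\sc Labourie} and {\sc Lemenant} \cite[Section 4]{LL} bound the holes in a projection of a sharp crack by integrating $u\cdot\xi$ along lines parallel to $\xi$. This is useful only if the jump has a component along $\xi$, which they arrange by turning the plane of projection a little. For \eqref{eq_AT}, the same computation says that $v$ almost vanishes somewhere on most lines, so that each line carries a surface energy of almost $1$. At small scales the normalized jump grows like a power. We can therefore turn a whole orthonormal frame until all its vectors see the jump, and pay only a power of the radius.

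We use this in three ways. Lines in generic directions give lower semicontinuity of the area, and hence flatness when the excess of energy is small (Proposition \ref{prop_flat}). Vertical lines show that the excess is almost a positive measure, so that a maximal function argument traps the damaged zone between two Lipschitz graphs. Horizontal lines bound the Dirichlet energy of these graphs with the sharp constant, which replaces the missing first variation. The excess then decays by the compactness scheme of {\sc De Giorgi} (see \cite{Maggi}). Stopping at bad balls and paying for a thin wall around them is borrowed from \cite{Lem,LLsep}. To handle $\eta$, we let the thickness of the wall depend pointwise on the displacement (Lemma \ref{lem_glue}).

\section{Definitions and statement of the main result}\label{definitions}

We fix $N\geq2$, a positive definite quadratic form $Q$ on symmetric matrices, $\vartheta\in(0,1)$ and $\sigma\in(0,1]$. Unless stated otherwise, constants depend only on these data, and $A\lesssim B$ means $A\leq CB$. We set $m=N-1$ and $\kappa=\sigma/20$. We write $x=(x',x_N)$, and $B'_r$ is the ball of $\R^m$ of radius $r$ and measure $\omega_mr^m$. A rigid motion is an affine map with skew-symmetric gradient.

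\medskip\noindent{\bf Minimizers.}
A \emph{pair} in an open set $\Omega$ consists of $u\in H^1_{\rm loc}(\Omega;\R^N)$ and $v\in H^1_{\rm loc}(\Omega;[0,1])$. We always write $w=1-v$. Given $\eps,\eta>0$, we set
$$E(u,v;A)=\int_A(v^2+\eta)Q(e(u)),\qquad S(w;A)=\int_A\eps|\nabla w|^2+\frac{w^2}{4\eps}.$$
We let $F=E+S$ and denote its density by $\ff$. When the pair is clear we write $F(A)$. Note that the density of $S$ is at least $w|\nabla w|$. A pair of finite energy is a \emph{minimizer} if no modification in a compact subset of $\Omega$ lowers $F$. Its \emph{damaged zone} is the relatively closed set
$$D=\spt(\vartheta-v)_+ .$$
Thus $v\geq\vartheta$ a.e. outside $D$.

\medskip\noindent{\bf Rescaling.}
If $(u,v)$ is a minimizer, then $(r^{-1/2}u(x+r\,\cdot),v(x+r\,\cdot))$ is a minimizer for the parameters $(\eps/r,\eta)$. Energies are multiplied by $r^{-m}$.

\medskip\noindent{\bf Local Hausdorff convergence.}
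Relatively closed sets $D_k$ converge to $K$ in $\Omega$ if, on each compact subset, the points of $D_k$ are uniformly close to $K$ and conversely. Every sequence has a convergent subsequence.

\medskip\noindent{\bf Jump and excess.}
Let $C(x,r,\nu)$ be the open cylinder with center $x$, axis $\nu$, radius $r$ and height $2r$, and let $C_r=C(0,r,e_N)$. Its \emph{caps} $C^\pm$ are the parts where $\pm(y-x)\cdot\nu>r/4$. Let $c^\pm$ be the averages of $u$ on the caps. We define the normalized jump, the excess and a combined quantity by
$$b=\frac{c^+-c^-}{\sqrt r},\qquad \mathcal E=\frac{F(C(x,r,\nu))}{r^m}-\omega_m,\qquad X=\mathcal E_++|b|^{-\kappa}+\Big(\frac\eps r\Big)^\kappa .$$
They depend on $(x,r,\nu)$ and are invariant under rescaling.

\begin{definition}
A cylinder $C(x,r,\nu)\subset\Omega$ is \emph{admissible} if $x\in D$, $\eps\leq r$,
$$\int_{C^+\cup C^-}|\nabla u|^2\leq r^m\qquad\text{and}\qquad \eta\,(1+|b|^2)\leq(\eps/r)^{1+\sigma}.$$
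\end{definition}

The first inequality normalizes the rotations on both sides. The second says that the residual stiffness is negligible for the given jump. We can now state the main result.

\begin{theorem}[Uniform epsilon-regularity]\label{thm_eps}
There are $\delta_0,\gamma>0$ and $C\geq1$ with the following property. Let $(u,v)$ be a minimizer for which $C_{r_0}$ is admissible and $X(0,r_0,e_N)\leq\delta_0$. Then there is a $1$-Lipschitz function $f:\R^m\to\R$ such that:
\begin{enumerate}[label=(\roman*)]
\item $|x_N-f(x')|\leq C\eps$ for all $x\in D\cap C_{r_0/16}$, and $\dist((x',f(x')),D)\leq C\eps$ for all $x'\in B'_{r_0/16}$;
\item for $x'\in B'_{r_0/32}$ and $\eps\leq r\leq r_0/32$, there is an affine function $\ell$ with
$$\sup_{B'(x',r)}|f-\ell|\leq Cr\Big[\Big(\frac r{r_0}\Big)^\gamma+\Big(\frac\eps r\Big)^\gamma\Big].$$
\end{enumerate}
\end{theorem}

\section{Preliminaries}

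\subsection{Korn inequalities}

The Korn--Poincar\'e inequality holds with a uniform constant on domains of unit size that are star-shaped with respect to a ball of fixed radius \cite{OSY}. Let $U\in H^1$ on a ball or cylinder of unit size, and assume that $U$ vanishes outside a set $Z$ of at most half the measure. The inequalities of Korn and Sobolev, and the embedding of $BD$ in $L^{N/(N-1)}$ \cite{Temam}, give
\begin{equation}\label{eq_small}
\begin{gathered}
\int|\nabla U|^2\lesssim\int|e(U)|^2,\qquad \int|U|^2\lesssim|Z|^{1/N}\int|e(U)|^2,\\
\int|U|\lesssim|Z|^{1/N}\int|e(U)|.
\end{gathered}
\end{equation}
By treating $\{v<1/2\}$ and $\{v\geq1/2\}$ separately, we also have the pointwise bound
\begin{equation}\label{eq_young}
\sqrt{\eta/\eps}\,|e(u)|\lesssim\ff+\sqrt{\eta/\eps}\;v|e(u)|.
\end{equation}

We use the space $GSBD^2$ of {\sc Dal Maso} \cite{DM}. Its elements have a countably rectifiable jump set $J_u$ of finite measure, and $e(u)\in L^2$. It contains the product of an $H^1$ function with the indicator of a set of finite perimeter. It also contains every function with $e(u)\in L^2$ that is $H^1_{\rm loc}$ outside a closed set of finite $\HH^m$ measure.

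\begin{theorem}[Cagnetti, Chambolle, Scardia \cite{CCS}]\label{thm_CCS}
Let $V$ be a bounded connected Lipschitz open set. For every $u\in GSBD^2(V)$ there are a set $Z\subset V$ and a rigid motion $a$ such that
$$|Z|\leq C_V\,\HH^m(J_u)^{N/m},\qquad\int_{V\setminus Z}|u-a|^2\leq C_V\int_V|e(u)|^2.$$
\end{theorem}

\subsection{A crack along a graph}

Let $\phi:\R^m\to[-\rho/2,\rho/2]$ be Lipschitz, $u^\pm\in H^1(C_\rho;\R^N)$, $s\in(0,1]$ and $\eps<\rho/4$. Put $d=x_N-\phi(x')$. The pair \emph{built on} $(\phi,u^+,u^-,s)$ is the usual recovery pair:
$$\bar w=\exp\Big(-\frac{(|d|-s\eps)_+}{2\eps}\Big),\qquad \bar u=\chi u^++(1-\chi)u^-,$$
where $\chi$ is $\frac12+\frac{d}{2s\eps}$ truncated to $[0,1]$. Integrating in $x_N$ gives
\begin{equation}\label{eq_rec1}
S(\bar w;C_\rho)\leq\int_{B'_\rho}1+\frac{|\nabla\phi|^2}2+\frac s2 .
\end{equation}
In the strip $T=\{|d|<s\eps\}$ we have $\bar v=0$. The trace inequality on the vertical translates of the graph gives
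\begin{equation}\label{eq_rec2}
\begin{aligned}
\int_T|e(\bar u)|^2&\lesssim\sum_\pm\|e(u^\pm)\|_{L^2}^2+\frac{\|u^+-u^-\|^2_{H^1}}{s\eps},\\
\int_T|e(\bar u)|&\lesssim\sum_\pm\|e(u^\pm)\|_{L^2}+\|u^+-u^-\|_{H^1}.
\end{aligned}
\end{equation}
The constants depend on $\rho$ and on the Lipschitz constant of $\phi$. Both will be under control.

\subsection{Gluing a competitor}

In this subsection $\|x\|$ is either $|x|$ or $\max(|x'|,|x_N|)$, and $O_\rho=\{\|x\|<\rho\}$.

\begin{lemma}\label{lem_glue}
Let $(u,v)$ be a minimizer in $O_1$. Let $0<\rho_1<\rho_1+\lambda<1$, $A=O_{\rho_1+\lambda}\setminus\overline O_{\rho_1}$ and $0<\delta<\lambda/8$. Let $(\bar u,\bar v)$ be a pair of class $H^1$ in $O_{\rho_1+\lambda}$, and put $U=u-\bar u$. Let $W\in H^1(A;[0,1])$ be equal to $1$ a.e. on $A\cap\{U\neq0\}$. Assume that $\eps\leq\delta$, or that $\bar v=v$ in $A$. Then there is $\rho\in(\rho_1,\rho_1+\lambda)$ such that
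$$F(u,v;O_\rho)\leq F(\bar u,\bar v;O_\rho)+C\lambda^{-1}\mathcal R,$$
where
\begin{multline*}
\mathcal R=\int_A\Big(1+\frac\eps\delta\Big)W^2+\sqrt{\frac\eta\eps}\,|U|+\frac\eta\delta|U|^2+\delta\eta\big(|\nabla U|^2+|e(u)|^2\big)\\
+\min(\eps,\delta)\Big(\eps\int_A|\nabla W|^2+S(w;A)+S(\bar w;A)\Big).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\rho\in(\rho_1+2\delta,\rho_1+\lambda-2\delta)$. On $A$ we define
$$d=\min\big(\delta,\ \eps+\sqrt{\eta\eps}\,|U|\big),\qquad s=\frac{\|x\|-\rho}{d}.$$
On $\{|s|\leq2\}$ we have $|\nabla s|\leq(1+2|\nabla d|)/d$. Where $d<\delta$, we have $d\geq\eps$, $d\geq\sqrt{\eta\eps}|U|$ and $|\nabla d|\leq\sqrt{\eta\eps}|\nabla U|$. Hence, a.e. on $\{|s|\leq2\}$,
\begin{equation}\label{eq_grads}
(\eps+\eta|U|^2)|\nabla s|^2\lesssim
\begin{cases}\eps^{-1}+\eta|\nabla U|^2&\text{if }d<\delta,\\ \delta^{-2}(\eps+\eta|U|^2)&\text{if }d=\delta.\end{cases}
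\end{equation}

Set $u'=\bar u+\min(1,s_+)U$ in $A$, and extend it by $\bar u$ inside and by $u$ outside. Let $H:\R\to[0,1]$ be $1$-Lipschitz, equal to $1$ on $[0,1]$ and to $0$ outside $(-1,2)$. If $\bar v=v$ in $A$, let $w_0$ be $\bar w$ in $O_\rho$ and $w$ outside. Otherwise let $w_0=\max(\zeta w,\bar\zeta\bar w)$. Here $\zeta$ is $1$ outside $O_\rho$, $\bar\zeta$ is $1$ in $O_\rho$, and both decrease linearly to $0$ over a layer of width $\eps$. Finally set $w'=\max(w_0,H(s)W)$. By \eqref{eq_grads}, $(u',1-w')$ is a pair. It agrees with $(u,v)$ outside $\overline O_{\rho+2\delta}$.

In $O_\rho$ we have $u'=\bar u$ and $w'\geq\bar w$. Outside $O_\rho$ we have $w'\geq w$, and $e(u')=e(u)$ a.e. except on $\{0<s<1,\,U\neq0\}$, where $w'=1$. The surface energy of a maximum is at most the sum of the surface energies. So minimality gives $F(u,v;O_\rho)\leq F(\bar u,\bar v;O_\rho)+CR(\rho)$, with
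\begin{multline*}
R(\rho)=\int_{\{|s|\leq2\}}W^2\Big(\frac1\eps+(\eps+\eta|U|^2)|\nabla s|^2\Big)+\eps|\nabla W|^2+\eta\big(|\nabla U|^2+|e(u)|^2\big)\\
+S(w;A_\rho)+S(\bar w;A_\rho),
\end{multline*}
where $A_\rho=\{|\|x\|-\rho|<\min(\eps,\delta)\}$.

We now integrate in $\rho$. A point $x$ satisfies $|s|\leq2$ for a set of radii of length at most $4d(x)$. We have $d\leq\delta$ and $d/\eps\leq1+\sqrt{\eta/\eps}|U|$. Moreover $d=\min(\eps,\delta)$ a.e. where $\nabla W\neq0$. With \eqref{eq_grads}, this yields $\int R(\rho)\,d\rho\lesssim\mathcal R$.
\end{proof}

\section{Lower density bound}

We need a diffuse form of the density bound of {\sc De Giorgi}, {\sc Carriero} and {\sc Leaci} \cite{DCL}. We follow their scheme, as adapted to elasticity in \cite{CCI}. In the next lemma $\eps$ may be large.

\begin{lemma}\label{lem_decay0}
There are $\theta_*\in(0,1/8)$ and $c_*>0$ with the following property. Let $(u,v)$ be a minimizer in $B_1$ with $\eta\leq\min(1,\eps)$. If $F(B_1)\leq c_*(1+\eps)$ and $\fint_{B_1}w^2\leq c_*$, then $F(B_{\theta_*})\leq\theta_*^{N-1/2}F(B_1)$.
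\end{lemma}

\begin{proof}
Consider a sequence of minimizers satisfying the hypotheses with a constant $c\to0$ in place of $c_*$. We omit the index and assume that $F_0=F(B_1)>0$. It suffices to show that, along a subsequence, $\limsup F(B_\theta)/F_0\lesssim\theta^N$ for $\theta<1/8$.

\step{Step 1. The bad set.}
Let $\tau>0$ be a small dimensional constant, and let $\alpha\to0$ slowly. Put $\Theta(\rho)=\rho^{N-1}+\eps\rho^{N-2}$. Let $Z$ be the set of $x\in\overline B_{3/4}$ such that, for some $\rho\leq1/8$,
$$S(w;B(x,\rho))>\tau\Theta(\rho)\qquad\text{or}\qquad\fint_{B(x,\rho)}w>\alpha .$$
The set $G=\overline B_{3/4}\setminus Z$ is compact, and $w\leq\alpha$ a.e. on $G$.

The points of the first kind are covered by balls $B(x_j,5\rho_j)$ with $\sum\Theta(\rho_j)\leq F_0/\tau$. Since $\Theta(\rho)\geq(1+\eps)\rho^m$, we have $\rho_j^m\lesssim c$. Let $W_1$ be the supremum of the standard cut-off functions that equal $1$ on these balls and vanish outside the doubled balls. Then
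$$\eps\int|\nabla W_1|^2\lesssim F_0,\qquad(1+\eps)|\{W_1>0\}|\lesssim c^{1/m}F_0.$$

For the points of the second kind, let $g$ be $(w-\alpha/4)_+$ multiplied by a cut-off function of $B_1$ equal to $1$ on $B_{7/8}$. As $|\{w>\alpha/4\}|\lesssim c/\alpha^2$, the Sobolev--Poincar\'e inequality gives
$$\int|\nabla g|^2\lesssim\frac{F_0}\eps,\qquad\int g^2\lesssim\min\Big(\eps,\frac{(c/\alpha^2)^{1/N}}\eps\Big)F_0 .$$
Hence $(1+\eps)\int g^2\lesssim(c/\alpha^2)^{1/(2N)}F_0$. The maximal operator $\mathcal M$ satisfies $\|\mathcal Mg\|_2\lesssim\|g\|_2$ and $\|\nabla\mathcal Mg\|_2\lesssim\|\nabla g\|_2$ \cite{Kin}. Put $W_2=\min(1,(4\mathcal Mg/\alpha-1)_+)$ and $W=\max(W_1,W_2)$. Then $W=1$ on $Z$. If $\alpha\to0$ slowly enough,
\begin{equation}\label{eq_W}
\eps\int|\nabla W|^2\lesssim\alpha^{-2}F_0,\qquad(1+\eps)|\{W>0\}|\leq\alpha^{10N}F_0 .
\end{equation}
In particular $|Z|\leq\alpha^{10N}\min(1,F_0)$.

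\step{Step 2. There is $\tilde u\in H^1(B_{5/8})$ with $\tilde u=u$ on $G$ and $\int|e(\tilde u)|^2\lesssim F_0$.}
For $x\in G$ and $\rho\leq1/8$ we have $\int_{B(x,\rho)}w|\nabla w|\lesssim\sqrt\tau\rho^m$. This is immediate if $\rho\geq\eps$. If $\rho<\eps$, it follows from $\int_{B(x,\rho)}|\nabla w|^2\leq2\tau\rho^{N-2}$.

For large $j$, cover $B_{5/8}$ by balls $B_i=B(y_i,r_i)$ with $100r_i=\dist(y_i,G)+1/j$, the balls $B_i/5$ being disjoint. The balls $10B_i$ have bounded overlap, and two of them that meet have comparable radii. Let $(\phi_i)$ be a partition of unity with $\spt\phi_i\subset2B_i$ and $|\nabla\phi_i|\lesssim1/r_i$.

Each $10B_i$ lies in a ball of radius $110r_i\leq1/8$ centered on $G$. So there is $s\in(1/4,1/2)$ such that $\{w>s\}$ has perimeter $\lesssim\sqrt\tau r_i^m$ and measure $\lesssim\alpha r_i^N$ in $10B_i$. Apply Theorem \ref{thm_CCS} to $u\mathbf 1_{\{w\leq s\}}$. If $\tau$ is small, we get a rigid motion $a_i$ and a set $S_i\subset10B_i$ with
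$$|10B_i\setminus S_i|\leq\frac{|B_i|}{100},\qquad\int_{S_i}|u-a_i|^2\lesssim r_i^2\int_{10B_i}v^2|e(u)|^2 .$$
If $2B_i$ meets $2B_l$, then $S_i\cap S_l$ contains half of the smaller of $B_i$ and $B_l$. Since $a_i-a_l$ is affine,
$$\int_{2B_l}|a_i-a_l|^2\lesssim r_l^2\int_{10B_i\cup10B_l}v^2|e(u)|^2.$$
Let $\tilde u_j=\sum\phi_ia_i$. On $B_l$, the strain $e(\tilde u_j)$ is the symmetric part of $\sum_i(a_i-a_l)\otimes\nabla\phi_i$. Thus $\int|e(\tilde u_j)|^2\lesssim F_0$.

Comparing $a_i$ with the rigid motion given by the usual Korn--Poincar\'e inequality, we also get $\int_{10B_i}|u-a_i|^2\lesssim r_i^2\int_{10B_i}|e(u)|^2$. The balls $2B_i$ that meet $G$ have $r_i\lesssim1/j$. Hence $\tilde u_j$ is bounded in $H^1$ and tends to $u$ in $L^2(G\cap B_{5/8})$. We take for $\tilde u$ a weak limit.

\step{Step 3. Energy comparison.}
Along a subsequence, $\eta\to\eta_\infty$ and $(\tilde u-a)/\sqrt{F_0}\rightharpoonup z$ in $H^1(B_{5/8})$ for suitable rigid motions $a$. The measures $F_0^{-1}(\ff+|e(\tilde u)|^2)dx$ converge to some $\mu$. Since $|Z|\to0$ and $w\leq\alpha$ on $G$, every open set $O\subset B_{5/8}$ satisfies
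\begin{equation}\label{eq_lsc0}
\liminf E(u,v;O)/F_0\geq(1+\eta_\infty)\int_OQ(e(z)).
\end{equation}

Fix $\rho_0\in(1/4,1/2)$ with $\mu(\partial B_{\rho_0})=0$. Let $z_*$ minimize $\int Q(e(\cdot))$ among functions equal to $z$ outside $B_{\rho_0}$. Let $\bar w$ minimize $S$ among functions equal to $w$ outside $B_{\rho_0}$; it takes values in $[0,1]$. For small $\lambda$, take a cut-off $\chi$ between $B_{\rho_0}$ and $B_{\rho_0+\lambda}$, and set
$$\bar u=\chi\,(a+\sqrt{F_0}\,z_*)+(1-\chi)\tilde u.$$
We apply Lemma \ref{lem_glue} with $\rho_1=\rho_0+\lambda$ and $\delta=\alpha^3$. In $A$ we have $\bar v=v$ and $U=u-\tilde u$. By \eqref{eq_small} and \eqref{eq_young}, applied in $B_{5/8}$,
$$\eta\int_A|\nabla U|^2\lesssim F_0,\qquad\eta\int_A|U|^2\lesssim|Z|^{1/N}F_0,$$
$$\sqrt{\eta/\eps}\int_A|U|\lesssim|Z|^{1/N}\big(F_0+\sqrt{|Z|F_0}\big).$$
Together with \eqref{eq_W}, this gives $\mathcal R=o(F_0)$.

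The energy of $(\bar u,\bar v)$ in $B_{\rho_0+2\lambda}\setminus B_{\rho_0}$ is at most $CF_0\,\mu(\overline B_{\rho_0+2\lambda}\setminus B_{\rho_0})+o(F_0)$. Moreover $S(w)=S(\bar w)+S(w-\bar w)$ in $B_{\rho_0}$. Letting $\lambda\to0$, we obtain
$$\limsup\frac{E(u,v;B_{\rho_0})+S(w-\bar w;B_{\rho_0})}{F_0}\leq(1+\eta_\infty)\int_{B_{\rho_0}}Q(e(z_*)).$$
By \eqref{eq_lsc0}, it follows that $z=z_*$, that $S(w-\bar w;B_{\rho_0})=o(F_0)$, and that
$$\limsup E(u,v;B_\theta)/F_0\leq2\int_{B_\theta}Q(e(z)).$$
The right-hand side is $\lesssim\theta^N$ by interior elliptic regularity. Finally $\Delta\bar w=\bar w/(4\eps^2)$ in $B_{\rho_0}$, so $\bar w^2$ and $|\nabla\bar w|^2$ are subharmonic. Hence $S(\bar w;B_\theta)\lesssim\theta^NF_0$.
\end{proof}

\begin{proposition}\label{prop_density}
Let $(u,v)$ be a minimizer in $B(x_0,r)$, with $\eta\leq\eps/r\leq1$. If $x_0\in D$, then $F(B(x_0,r))\gtrsim r^m$.
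\end{proposition}

\begin{proof}
Rescale so that $r=2$; then $\eps\leq2$. Assume that $F_0=F(B(x_0,2))$ is small. Let $x\in B(x_0,1)$, $\rho_j=\theta_*^j$ and $B_j=B(x,\rho_j)$. We claim that for all $j$,
\begin{equation}\label{eq_ind0}
F(B_j)\leq\rho_j^{N-1/2}F_0\qquad\text{and}\qquad\fint_{B_j}w^2\lesssim F_0 .
\end{equation}
By Lemma \ref{lem_decay0}, the two bounds at rank $j$ imply the first one at rank $j+1$. The second one follows from the first at ranks $\leq j$. Indeed, if $\rho_j\geq\theta_*\eps$, then $\fint_{B_j}w^2\lesssim\eps\rho_j^{-1/2}F_0\lesssim F_0$. For $\rho_i<\eps$, the Poincar\'e inequality bounds the $L^2$ mean oscillation of $w$ on $B_i$ by $C\sqrt{F_0}(\rho_i/\eps)^{3/4}$, and these terms have a sum $\lesssim\sqrt{F_0}$.

By \eqref{eq_ind0}, $w^2\lesssim F_0$ a.e. in $B(x_0,1)$. For small $F_0$ this contradicts $x_0\in D$.
\end{proof}

\begin{corollary}\label{cor_limit}
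Let $(u_k,v_k)$ be minimizers in $\Omega$ with bounded energy and $\eta_k\leq\eps_k\to0$. Along a subsequence, $\ff_k\,dx$ converges to a measure $\mu$, $D_k$ converges to a set $K$, and:
\begin{enumerate}[label=(\roman*)]
\item $\mu(B(x,r))\gtrsim r^m$ for $x\in K$ and small $r$; in particular $\HH^m(K)<\infty$;
\item for each component $O$ of $\Omega\setminus K$, there are rigid motions $a_k^O$ such that $u_k-a_k^O$ is bounded in $H^1_{\rm loc}(O)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Item (i) follows from Proposition \ref{prop_density}. On each compact subset of $\Omega\setminus K$ we have $v_k\geq\vartheta$ for large $k$, so (ii) follows from Korn's inequality.
\end{proof}

\section{Size of holes and flatness}

\subsection{Slicing}

The next two lemmas are the diffuse form of the argument in \cite[Sections 4.2 and 4.3]{LL}.

\begin{lemma}\label{lem_slice}
Let $(u,v)$ be a pair and $\xi$ a unit vector. On almost every line parallel to $\xi$, the following holds for each segment $[p,q]\subset\Omega$. If $v_*$ is the minimum of $v$ on $[p,q]$, then
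\begin{equation}\label{eq_slice1}
\begin{gathered}
v_*\,|(u(q)-u(p))\cdot\xi|\leq\int_{[p,q]}v|e(u)|,\\
\int_{[p,q]}w|\partial_\xi w|\geq1-2v_*-w(p)^2-w(q)^2 .
\end{gathered}
\end{equation}
Consequently, for any $c^\pm\in\R^N$ such that $b=c^+-c^-$ satisfies $b\cdot\xi\neq0$,
\begin{equation}\label{eq_slice2}
v_*\leq R(p,q)\qquad\text{and}\qquad\int_{[p,q]}w|\partial_\xi w|\geq1-R(p,q),
\end{equation}
where
$$R(p,q)=w(p)^2+w(q)^2+\frac2{|b\cdot\xi|}\Big(\int_{[p,q]}v|e(u)|+|u(p)-c^-|+|u(q)-c^+|\Big).$$
\end{lemma}

\begin{proof}
The derivative of $u\cdot\xi$ along the line is $e(u)\xi\cdot\xi$, which gives the first inequality. The second holds because $w^2/2$ rises to $(1-v_*)^2/2$ and comes back. For \eqref{eq_slice2}, use the triangle inequality and $v_*\leq1$.
\end{proof}

We say that a unit vector $\xi$ is \emph{transversal} to $b$ if $|b\cdot\xi|\geq|b|^{1/2}$.

\begin{lemma}\label{lem_frame}
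If $|b|$ is large, every orthonormal frame is within $C|b|^{-1/2}$ of an orthonormal frame whose vectors are all transversal to $b$.
\end{lemma}

\begin{proof}
Put $\lambda=|b|^{-1/2}$. Replace by $2\lambda$ each coordinate of $b/|b|$ whose modulus is less than $2\lambda$, and normalize. We obtain a unit vector within $C\lambda$ of $b/|b|$, all of whose coordinates have modulus at least $\lambda$. A rotation within $C\lambda$ of the identity sends this vector to $b/|b|$. Apply that rotation to the frame.
\end{proof}

\subsection{Small excess implies flatness}

\begin{proposition}\label{prop_flat}
Let $(u_k,v_k)$ be minimizers in $C_1$ with $\eta_k\leq\eps_k\to0$, $0\in D_k$ and $\limsup F(u_k,v_k;C_1)\leq\omega_m$. Assume that there are vectors $c_k^\pm$ with $|c_k^+-c_k^-|\to\infty$ such that $u_k-c_k^\pm$ is bounded in measure on the cap $C^\pm$. Then $D_k$ converges to $\{x_N=0\}$ in $C_1$, and $E(u_k,v_k;C_1)\to0$.
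\end{proposition}

\begin{proof}
It suffices to argue along a subsequence. Take $\mu$, $K$ and $a_k^O$ from Corollary \ref{cor_limit}, and let $\mu_S\leq\mu$ be the limit of the surface energy densities. We may assume that for each component $O$, either $a_k^O-c_k^+$ is bounded, or its norm tends to infinity and its normalization converges to a nonzero rigid motion. Let $A$ be the union of the components of the first type. Up to null sets, $A$ contains $C^+$ and is disjoint from $C^-$. For almost every $\xi$, the function $(u_k-c_k^+)\cdot\xi$ is bounded in measure on $A$, and its modulus tends to infinity in measure outside $A$.

Fix such a $\xi$, a nonnegative $\psi\in C_c(C_1)$ and a small $h>0$. Consider the points $p$ for which exactly one of $p$ and $p+h\xi$ is in $A$. By the first inequality in \eqref{eq_slice1}, the minimum of $v_k$ on $[p,p+h\xi]$ tends to $0$ in measure on this set. Also $w_k\to0$ in $L^2$. So the second inequality gives
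$$\int\psi(p)\,|\mathbf 1_A(p+h\xi)-\mathbf 1_A(p)|\,dp\leq\int_0^h\!\!\int\psi(y-s\xi)\,d\mu_S(y)\,ds .$$
Dividing by $h$ and letting $h\to0$, we get $|D_\xi\mathbf 1_A|\leq\mu_S$. As this holds for a dense set of directions, $|D\mathbf 1_A|\leq\mu_S$. Therefore
$$\omega_m\leq|D_N\mathbf 1_A|(C_1)\leq|D\mathbf 1_A|(C_1)\leq\mu_S(C_1)\leq\mu(C_1)\leq\omega_m .$$
All these quantities are equal. Hence $A=C_1\cap\{x_N>s\}$ a.e. for some $s$, the measure $\mu$ is the area measure of $\{x_N=s\}$, and the elastic energy tends to $0$. The set $K$ lies in this hyperplane by Corollary \ref{cor_limit}(i). It contains the hyperplane because $A$ is a union of components of $C_1\setminus K$. Finally $s=0$ since $0\in K$.
\end{proof}

\begin{lemma}\label{lem_prop}
There is $\theta_0\in(0,1/200]$ such that for each $\theta\in(0,\theta_0]$, the following holds for some $\delta(\theta)>0$. Let $(u,v)$ be a minimizer, and let $C(x,r,\nu)$ be admissible with $X\leq\delta(\theta)$. Then
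\begin{equation}\label{eq_flat}
D\cap C(x,15r/16,\nu)\subset\{z:|(z-x)\cdot\nu|\leq\theta^Nr\}.
\end{equation}
Moreover, if $y\in D\cap C(x,7r/8,\nu)$ and $|\nu'-\nu|\leq1/16$, then $C(y,\theta r,\nu')$ is admissible and
$$|b(y,\theta r,\nu')|\geq\frac{|b(x,r,\nu)|}{2\sqrt\theta}.$$
\end{lemma}

\begin{proof}
We may assume that the cylinder is $C_1$. If $\delta(\theta)$ is small, Proposition \ref{prop_flat} gives \eqref{eq_flat} and $E(u,v;C_1)\leq\theta^N$. Let $V^\pm=C_{15/16}\cap\{\pm x_N>\theta^N\}$. There $v\geq\vartheta$, so Korn's inequality gives matrices $A^\pm$ with $\int_{V^\pm}|\nabla u-A^\pm|^2\lesssim\theta^N$. Admissibility implies $|A^\pm|\lesssim1$.

The caps of $C(y,\theta,\nu')$ lie in $V^\pm$. So the integral of $|\nabla u|^2$ over them is at most $C\theta^N\leq\theta^m$, if $\theta_0$ is small. By the Poincar\'e inequality, the averages of $u$ on these caps differ from $c^\pm$ by at most $C\theta^{-N/2}$. For small $\delta(\theta)$, the modulus of the new jump is thus between $|b|/(2\sqrt\theta)$ and $2|b|/\sqrt\theta$. The condition on $\eta$ is preserved provided that $4\theta_0^\sigma\leq1$.
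\end{proof}

\section{Decay of the excess}

\begin{proposition}\label{prop_decay}
There are $\theta\in(0,\theta_0]$, $\delta_1>0$ and $C_1\geq1$ with the following property. Let $(u,v)$ be a minimizer, and let $C(x,r,\nu)$ be admissible with $X=X(x,r,\nu)\leq\delta_1$.
\begin{enumerate}[label=(\roman*)]
\item Every point of $D\cap C(x,r/2,\nu)$ is within $X^{1/(N+2)}r$ of $x+\nu^\perp$. Every point of $(x+\nu^\perp)\cap C(x,r/2,\nu)$ is within the same distance of $D$.
\item For each $y\in D\cap C(x,r/8,\nu)$, there is a unit vector $\nu'$ with $|\nu'-\nu|\leq C_1\sqrt X$ such that $C(y,\theta r,\nu')$ is admissible and
$$X(y,\theta r,\nu')\leq\frac X2+\Big(\frac\eps{\theta r}\Big)^\kappa .$$
\end{enumerate}
\end{proposition}

\begin{proof}
We will take $\theta$ so small that $(2\sqrt\theta)^\kappa\leq1/4$. By Lemma \ref{lem_prop}, item (ii) then reduces to $\mathcal E(y,\theta r,\nu')\leq X/4$.

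Consider a sequence of minimizers and admissible cylinders with $x=0$, $r=1$ and $X\to0$, together with points $y\in D\cap C(0,1/8,\nu)$. It is enough to prove (i) and (ii) along a subsequence, for fixed $\theta$ and $C_1$. We mostly omit the index $k$, and $o(\cdot)$ refers to $k\to\infty$. The choice of $\kappa$ gives
\begin{equation}\label{eq_powers}
\eps\leq X^{20},\qquad|b|^{-1/2}\leq X^{10},\qquad\frac\eta\eps(1+|b|^2)\leq X^{20}.
\end{equation}

By Lemma \ref{lem_frame}, we can choose coordinates in which $e_1,\dots,e_N$ are all transversal to $b$ and $|e_N-\nu|\lesssim X^{10}$. The original cylinder then contains $C_{r_1}$, where $r_1=1-CX^{10}$. We keep the original values of $c^\pm$ and $b$. By Proposition \ref{prop_flat},
\begin{equation}\label{eq_thin}
D\cap C_{3/4}\subset\{|x_N|\leq o(1)\}.
\end{equation}

\step{Step 1. Vertical lines.}
For $x'\in B'_{r_1}$, put
$$\Phi(x')=\int_{-1/2}^{1/2}\ff\,dx_N,\qquad\Phi_0(x')=\int_{-1/2}^{1/2}w|\partial_Nw|\,dx_N.$$
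Apply \eqref{eq_slice2} with $p=(x',-s)$ and $q=(x',s)$, and average over $s\in(1/3,1/2)$. These points lie in the original caps, where $u-c^\pm$ is bounded in $L^2$. As $\int w^2\lesssim\eps$, we obtain a function $R\geq0$ with
\begin{equation}\label{eq_vert}
\Phi_0\geq1-R,\qquad\int_{B'_{r_1}}R\lesssim X^{10}.
\end{equation}
For the same reason, the segments $\{x'\}\times[-1/2,1/2]$ that miss $D$ have a base of measure $\lesssim X^{10}$.

We define a nonnegative measure on $C_{r_1}$ by
$$X\Lambda_k=\big(\ff-w|\partial_Nw|\mathbf 1_{\{|x_N|<1/2\}}\big)dx+(\Phi_0-1+R)\,\HH^m\mres\{x_N=0\}.$$
It satisfies
\begin{equation}\label{eq_Lambda}
F(C_\rho)-\omega_m\rho^m=X\Lambda_k(C_\rho)+O(X^{10})\qquad\text{for }1/2\leq\rho\leq r_1 .
\end{equation}
In particular $\Lambda_k$ has bounded mass. Since
$$\ff-w|\partial_Nw|=(v^2+\eta)Q(e(u))+\eps|\nabla'w|^2+\Big(\sqrt\eps\,|\partial_Nw|-\frac w{2\sqrt\eps}\Big)^2,$$
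the integral over $C_{r_1}$ of each term on the right is $O(X)$. Also $\int|\Phi-1|\lesssim X$. It follows that
\begin{equation}\label{eq_P}
P(x'):=\int_{-1/2}^{1/2}\frac{w^2}\eps\,dx_N\quad\text{satisfies}\quad P\leq4\Phi\quad\text{and}\quad P\to2\text{ in }L^1(B'_{3/4}).
\end{equation}

\step{Step 2. Trapping $D$ between two Lipschitz graphs.}
Let $\Gamma$ be the set of points $p\in D\cap C_{3/4}$ such that
$$\fint_{B'(p',\rho)}|\Phi-1|\leq\frac{\delta(\theta_0)}{3\omega_m}\qquad\text{for all }\rho\leq\theta_0,$$
and let $\Gamma'$ be its projection on $\R^m$. By Step 1 and the weak maximal inequality, $|B'_{3/4}\setminus\Gamma'|\lesssim X$. Hence $\dist(\cdot,\Gamma')\lesssim X^{1/m}$ on $B'_{3/4}$.

Let $p\in\Gamma$. Then $\mathcal E(p,\rho,e_N)\leq\delta(\theta_0)/3$ for $\rho\leq\theta_0$. Apply Lemma \ref{lem_prop} to the original cylinder, and then repeatedly with center $p$. The jump increases at each step. So $C(p,\theta_0^j,e_N)$, $j\geq1$, is admissible with $X\leq\delta(\theta_0)$ as long as $(\eps/\theta_0^j)^\kappa\leq\delta(\theta_0)/3$. From \eqref{eq_flat} at these scales and \eqref{eq_thin}, we deduce
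$$|q_N-p_N|\leq\frac{|q'-p'|}{100}+C\eps\qquad\text{for }p\in\Gamma,\ q\in D\cap C_{3/4}.$$
We set
$$f(x')=\inf_{p\in\Gamma}\Big(p_N+\frac{|x'-p'|}{100}\Big),\qquad t(x')=\frac{\dist(x',\Gamma')}{50}+X^4.$$
Then $D\cap C_{3/4}\subset\{|x_N-f|\leq t\}$. On $B'_{3/4}$ we have
\begin{equation}\label{eq_t}
\sup|f|=o(1),\qquad\sup t\lesssim X^{1/m},\qquad\int t=o(X).
\end{equation}

The domains $V^\pm=C_{3/4}\cap\{\pm(x_N-f)>t\}$ are star-shaped with respect to fixed balls, and $v\geq\vartheta$ on them. By Korn's inequality and reflection across the graphs, there are rigid motions $a^\pm$ and functions $z_k^\pm$, bounded in $H^1(C_{2/3})$, such that
$$u^\pm:=a^\pm+\sqrt X\,z_k^\pm\quad\text{coincides with $u$ in }V^\pm\cap C_{2/3}.$$
Admissibility gives $|a^\pm-c^\pm|\lesssim1$ in $C_1$. Therefore
\begin{equation}\label{eq_uc}
\int_{V^\pm}|u-c^\pm|\lesssim1,\qquad\|u^+-u^-\|_{H^1(C_{2/3})}\lesssim1+|b|.
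\end{equation}

We can now use \eqref{eq_slice2} on the vertical segments with endpoints at heights $f\pm(t+s)$, and average over $s\in(X,2X)$. The error has integral $\lesssim X^9$. So the part of $B'_{3/4}\times(-1/2,1/2)$ where $|x_N-f|>t+2X$ carries an energy $\lesssim X$. With \eqref{eq_t}, this yields
\begin{equation}\label{eq_conc}
\int_{B'_{3/4}\times(-1/2,1/2)}|x_N-f(x')|\,\ff\,dx\lesssim X .
\end{equation}

\step{Step 3. Horizontal lines.}
Let $h=X^2$. For $i\leq m$ and $x'\in B'_{7/10}$, put $\Delta_if(x')=(f(x'+he_i)-f(x'))/h$. Fix $\beta\in(0,1/2)$ and let
$$T_i(x')=\int_{-\beta}^\beta\eps|\partial_iw|^2dx_N.$$
We denote by $T_i^h$ and $P^h$ the averages of $T_i$ and $P$ on $[x',x'+he_i]$.

Assume that $x'$ and $x'+he_i$ are in $\Gamma'$. Take a height between $f(x')$ and $f(x'+he_i)$, at distance more than $X^4$ from both. The horizontal segment at that height has one endpoint in $V^+$ and the other in $V^-$. We apply \eqref{eq_slice2} to it and integrate over these heights. By the Cauchy--Schwarz inequality,
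$$h|\Delta_if|\leq2X^4+R_i+h\,(T_i^hP^h)^{1/2}.$$
Here $\int R_i\lesssim X^{10}$, by \eqref{eq_uc} and the transversality of $e_i$.

Let $Y_i$ be the set where both endpoints are in $\Gamma'$, $R_i\leq X^3$ and $P^h\leq8$. Its complement has measure $\lesssim X$, because $P^h>8$ forces the average of $\Phi$ to exceed $2$. We have
\begin{equation}\label{eq_tilt}
|\Delta_if|\leq3X+(T_i^hP^h)^{1/2}\quad\text{on }Y_i,
\end{equation}
and $|\Delta_if|\leq1/100$ everywhere. Hence $\int|\Delta_if|^2\lesssim X$.

Let $\tilde f(x')$ be the average of $f$ on $x'+[0,h]^m$. Then $\tilde f$ is $\frac1{100}$-Lipschitz and $|\tilde f-f|\lesssim h$. Since $\partial_i\tilde f$ is an average of translates of $\Delta_if$, we have $\int_{B'_{2/3}}|\nabla\tilde f|^2\lesssim X$. Write $\tilde f=f_0+\sqrt Xg_k$, where $f_0$ is the mean of $\tilde f$ on $B'_{2/3}$. The Poincar\'e inequality and the Lipschitz bound give $|\tilde f-f_0|\lesssim X^{1/(N+1)}$. Together with Step 2 and $0\in D$, this proves (i).

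We extract a subsequence such that $g_k\rightharpoonup g$ and $z_k^\pm\rightharpoonup z^\pm$ in $H^1$, and $\Lambda_k\rightharpoonup\Lambda$ in $C_{2/3}$. We claim that
\begin{equation}\label{eq_lsc}
\Lambda\geq\Lambda_0:=\sum_\pm Q(e(z^\pm))\mathbf 1_{\{\pm x_N>0\}}\,dx+\frac12|\nabla g|^2\,\HH^m\mres\{x_N=0\}.
\end{equation}
The first term comes from the elastic part of $\Lambda_k$, by weak lower semicontinuity and because $v\to1$ in measure. For the second, note that $\Delta_if/\sqrt X\rightharpoonup\partial_ig$ in $L^2$. This weak limit is unchanged if we restrict to sets whose complement has vanishing measure. By \eqref{eq_P}, we may restrict to a subset of $Y_i$ on which $P^h\to2$ uniformly. Then \eqref{eq_tilt} gives
$$\frac12\int\psi|\partial_ig|^2\leq\liminf X^{-1}\int\psi\,T_i\qquad\text{for all nonnegative }\psi\in C_c(B'_{2/3}).$$
Summing over $i$ and letting $\beta\to0$ proves \eqref{eq_lsc}.

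\step{Step 4. Construction of the competitor.}
Let $\hat\Lambda$ be a weak limit of $\sum_\pm|\nabla z_k^\pm|^2dx+|\nabla g_k|^2\HH^m\mres\{x_N=0\}$. Fix $\rho_0\in(1/2,5/8)$ with $\hat\Lambda(\partial C_{\rho_0})=0$, and a small $\lambda>0$. Let $\chi$ be a Lipschitz cut-off on $\R$, equal to $1$ up to $\rho_0$ and to $0$ beyond $\rho_0+\lambda$. Put $\|x\|=\max(|x'|,|x_N|)$. Given smooth functions $g_*$ and $z_*^\pm$, we set
$$\phi=\tilde f+\sqrt X\,\chi(|x'|)(g_*-g_k),\qquad\bar u^\pm=u^\pm+\sqrt X\,\chi(\|x\|)(z_*^\pm-z_k^\pm).$$
Since $\sqrt Xg_k\to0$ uniformly, $\phi$ is $1$-Lipschitz and $\sup|\phi|=o(1)$. Let $(\bar u,\bar v)$ be built on $(\phi,\bar u^+,\bar u^-,X^2)$. By \eqref{eq_rec2}, \eqref{eq_uc} and \eqref{eq_powers}, the elastic energy in the strip is $o(X)$. So \eqref{eq_rec1} gives, uniformly for $\rho\in(\rho_0,\rho_0+2\lambda)$,
\begin{equation}\label{eq_upper}
\frac{F(\bar u,\bar v;C_\rho)-\omega_m\rho^m}X\leq I(z_*^\pm,g_*)+CJ_\lambda+o(1).
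\end{equation}
Here
$$I(z_*^\pm,g_*)=\sum_\pm\int_{C_{\rho_0}\cap\{\pm x_N>0\}}Q(e(z_*^\pm))+\frac12\int_{B'_{\rho_0}}|\nabla g_*|^2$$
and, with $A_\lambda=\overline C_{\rho_0+2\lambda}\setminus C_{\rho_0}$ and $A'_\lambda=A_\lambda\cap\{x_N=0\}$,
$$J_\lambda=\hat\Lambda(A_\lambda)+\sum_\pm\int_{A_\lambda}\Big(|\nabla z_*^\pm|^2+\frac{|z_*^\pm-z^\pm|^2}{\lambda^2}\Big)+\int_{A'_\lambda}\Big(|\nabla g_*|^2+\frac{|g_*-g|^2}{\lambda^2}\Big).$$

We apply Lemma \ref{lem_glue} with $\rho_1=\rho_0+\lambda$ and a fixed small $\delta$. Let $\bar u^0$ be the displacement built on $(\tilde f,u^+,u^-,X^2)$. In the gluing annulus $A$, the function $U$ agrees with $U^0=u-\bar u^0$. The latter is defined in $C_{2/3}$ and vanishes outside
$$L=\{|x_N-f|\leq t_1\},\qquad t_1=t+Ch.$$
By \eqref{eq_t}, $|L|=o(X)$. We take $W=(1-\dist(\cdot,L)/\eps)_+$. Then $\int_AW^2=o(X)$, and the last line of $\mathcal R$ is $O(\eps)$. Step 1, \eqref{eq_rec2} and \eqref{eq_small} give
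$$\eta\int_A|\nabla U|^2+|e(u)|^2\lesssim X,\qquad\eta\int_A|U|^2=o(X).$$

It remains to bound $\int_A|U|$. Let $\xi$ be a unit vector with $\xi_N>0$ and $|\xi'|\leq1/2$. A ray in direction $\xi$ from $x\in L$ leaves $L$ within a distance $3t_1(x')$, and $t_1$ stays comparable to $t_1(x')$ along the way. Integrating $U^0\cdot\xi$ along these rays, for $N$ independent directions, gives $\int_A|U|\lesssim\int_Lt_1|e(U^0)|$. By \eqref{eq_young} and \eqref{eq_rec2},
$$\sqrt{\eta/\eps}\int_A|U|\lesssim\int_{B'_{2/3}}t_1\Phi+\sqrt{\eta/\eps}\,(1+|b|)=o(X).$$
Therefore $\limsup\mathcal R/X\lesssim\delta$.

We combine Lemma \ref{lem_glue} with \eqref{eq_Lambda} and \eqref{eq_upper}, and let $\delta\to0$. This gives
$$\Lambda(C_{\rho_0})\leq I(z_*^\pm,g_*)+CJ_\lambda.$$
By density, this holds for all $H^1$ functions $z_*^\pm$ and $g_*$. If they agree with $z^\pm$ outside $C_{\rho_0}$ and with $g$ outside $B'_{\rho_0}$, then $J_\lambda\to0$ as $\lambda\to0$. So in that case, by \eqref{eq_lsc},
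$$I(z^\pm,g)=\Lambda_0(C_{\rho_0})\leq\Lambda(C_{\rho_0})\leq I(z_*^\pm,g_*).$$
It follows that $\Lambda=\Lambda_0$ in $C_{\rho_0}$ and that $g$ is harmonic in $B'_{\rho_0}$. Moreover $z^\pm$ solves the system of elasticity in the corresponding half cylinder, with zero traction on $\{x_N=0\}$. By elliptic regularity up to a flat boundary,
\begin{equation}\label{eq_elliptic}
|e(z^\pm)|\lesssim1\text{ in }C_{1/4}\cap\{\pm x_N>0\},\qquad|\nabla g|+|\nabla^2g|\lesssim1\text{ in }B'_{1/4}.
\end{equation}

\step{Step 5. Turning the cylinder.}
We may assume that $y\to(y'_\infty,0)$, and we put $\pi=\nabla g(y'_\infty)$. By Lemma \ref{lem_frame}, there is $\tau=\sqrt X\pi+O(X^{10})$ in $\R^m$ such that
$$\nu'=\frac{(-\tau,1)}{\sqrt{1+|\tau|^2}}$$
is transversal to $b$. By \eqref{eq_elliptic}, $|\nu'-\nu|\leq C_1\sqrt X$ for a fixed constant $C_1$.

Take $\psi\in C_c^\infty(B'(y'_\infty,3\theta);[0,1])$ equal to $1$ on $B'(y'_\infty,2\theta)$, and let $\Pi=\{|x_N|<3\theta\}$. The function $\psi(x'+x_N\tau)$ is constant along the lines parallel to $\nu'$. It equals $1$ on those that meet $C'=C(y,\theta,\nu')\subset\Pi$. On the other lines we use \eqref{eq_slice2}, with endpoints at heights $\pm s$ and an average over $s\in(2\theta,3\theta)$. By \eqref{eq_uc}, the total error is $o(X)$. This gives
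$$F(C')-\omega_m\theta^m\leq\int_\Pi\psi(x'+x_N\tau)\,\ff\,dx-\frac1{\sqrt{1+|\tau|^2}}\int\psi\,dx'+o(X).$$

We expand $\psi(x'+x_N\tau)=\psi(x')+x_N\,\tau\cdot\nabla\psi(x')+O(x_N^2X)$. By \eqref{eq_conc} and \eqref{eq_t}, the remainder contributes $o(X)$. By the definition of $\Lambda_k$ and Step 4,
$$\int_\Pi\psi\,\ff-\int\psi\,dx'\leq X\int_\Pi\psi\,d\Lambda_k\leq X\int_\Pi\psi\,d\Lambda_0+o(X).$$
By \eqref{eq_conc} and the bounds $\int|\Phi-1|\lesssim X$ and $|f-\tilde f|\lesssim X^2$,
$$\int_\Pi x_N\,\tau\cdot\nabla\psi\;\ff=\int\tilde f\,\tau\cdot\nabla\psi\,dx'+o(X)=-X\int\psi\,\pi\cdot\nabla g\,dx'+o(X).$$
Finally $(1+|\tau|^2)^{-1/2}=1-X|\pi|^2/2+o(X)$. Adding these estimates and using \eqref{eq_elliptic}, we find
\begin{align*}
\limsup\frac{F(C')-\omega_m\theta^m}X&\leq\frac12\int\psi|\nabla g-\pi|^2dx'+\sum_\pm\int_{\Pi\cap\{\pm x_N>0\}}\psi\,Q(e(z^\pm))\\
&\lesssim\theta^{m+1}.
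\end{align*}
The constant does not depend on $\theta$. For a small fixed $\theta$, we conclude that $\mathcal E(y,\theta,\nu')\leq X/4$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_eps}]
We may assume that $r_0=1$. Let $r_j=\theta^j$. We take $R$ large and then $\delta_0$ small. For $y\in D\cap C_{1/8}$, we apply Proposition \ref{prop_decay} to $C_1$, and then repeatedly with center $y$. As long as $r_j\geq R\eps$, we obtain admissible cylinders $C(y,r_j,\nu_j)$, $j\geq1$, such that
$$X_j:=X(y,r_j,\nu_j)\leq2^{-j}\delta_0+2(\eps/r_j)^\kappa\leq\delta_1,$$
$$|\nu_j-e_N|\lesssim\sqrt{\delta_0}+R^{-\kappa/2}.$$
Put $\beta_j=X_j^{1/(N+2)}$. Then $\beta_j\lesssim r_j^\gamma+(\eps/r_j)^\gamma$ for some $\gamma\in(0,1)$. We may also assume that $\beta_j$, $\delta_0^{1/(N+2)}$ and $|\nu_j-e_N|$ are at most $\theta/1000$.

Let $y,z\in D\cap C_{1/8}$. We use Proposition \ref{prop_decay}(i) in the cylinder with $r_{j+1}/4\leq|z-y|<r_j/4$, or in $C_1$ if $|z-y|\geq\theta/4$. This gives
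$$|z_N-y_N|\leq\frac{|z'-y'|}2+C\eps .$$
Define $f(x')$ as the infimum of $y_N+|x'-y'|/2$ over $y\in D\cap C_{1/8}$. Then $|z_N-f(z')|\leq C\eps$ on $D\cap C_{1/8}$.

Let $x'\in B'_{1/16}$, and let $d$ be its distance to the projection of $D\cap C_{1/8}$. By Proposition \ref{prop_decay}(i) in $C_1$, we have $d\leq\theta/100$. So the distance is attained at some $y$. Suppose that $d\geq R\eps$, and choose $j\geq1$ with $r_{j+1}/8<d\leq r_j/8$. The point of $y+\nu_j^\perp$ above $x'$ is within $\beta_jr_j<d$ of $D\cap C_{1/8}$, which is a contradiction. Hence $d\lesssim\eps$, and (i) follows.

Item (ii) follows from the Lipschitz bound if $r\lesssim\eps$ or $r\geq\theta/16$. Otherwise, choose $y\in D$ within $C\eps$ of $(x',f(x'))$, and $j\geq1$ with $r_{j+1}/16\leq r<r_j/16$. Each point of the graph over $B'(x',r)$ is within $C\eps$ of $D\cap C(y,r_j/2,\nu_j)$. It is therefore within $C\eps+\beta_jr_j$ of $y+\nu_j^\perp$. We take for $\ell$ the function whose graph is this hyperplane.
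\end{proof}

\section{Convergence of the damaged zones}

To prove Theorem \ref{thm_conv}, we show that the hypotheses of Theorem \ref{thm_eps} hold near almost every point of the limit. We start with an upper bound for the energy.

\begin{lemma}\label{lem_upper}
Let $(u_k,v_k)$ be minimizers in $C_1$ with bounded energy and $\eps_k\to0$. Assume that there are vectors $c_k^\pm$ such that $u_k-c_k^\pm\to0$ in measure on $C_1\cap\{\pm x_N>0\}$ and
$$s_k^2:=\frac{\eta_k}{\eps_k}\big(1+|c_k^+-c_k^-|^2\big)\to0 .$$
Then $\limsup F(u_k,v_k;C_\rho)\leq\omega_m\rho^m$ for all $\rho<1$. If $c_k^+=c_k^-$, the limit is $0$.
\end{lemma}

\begin{proof}
We argue along a subsequence, with $\mu$ and $K$ from Corollary \ref{cor_limit}. Let $(\bar u^0,\bar v)$ be built on $(0,c_k^+,c_k^-,s_k)$. If $c_k^+=c_k^-$, take $(c_k^+,1)$ instead. By \eqref{eq_rec1} and \eqref{eq_rec2}, its energy in $C_\rho$ is at most $\omega_m\rho^m+o(1)$ in the first case, and is $0$ in the second.

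Fix $\rho<\rho_0<\rho_2<1$ with $\mu(\partial C_{\rho_0})=0$, and a small $\lambda$. The compact set $(K\cup\{x_N=0\})\cap\overline C_{\rho_2}$ is Lebesgue-null. Take a smooth $\psi$ with values in $[0,1]$, equal to $1$ near this set, and whose support $Z$ has small measure. On $\overline C_{\rho_2}\cap\spt(1-\psi)$ we have $v_k\geq\vartheta$ for large $k$. There $u_k-\bar u^0\to0$ in $L^2$, by Corollary \ref{cor_limit}(ii) and Rellich's theorem.

Let $\chi$ be a cut-off between $C_{\rho_0}$ and $C_{\rho_0+\lambda}$, and set
$$\bar u=\bar u^0+(1-\chi)(1-\psi)(u_k-\bar u^0).$$
In $C_{\rho_0+2\lambda}$, the energy of $(\bar u,\bar v)$ exceeds that of $(\bar u^0,\bar v)$ by at most $C\mu(\overline C_{\rho_0+2\lambda}\setminus C_{\rho_0})+o(1)$.

We apply Lemma \ref{lem_glue} with $\rho_1=\rho_0+\lambda$ and $W=(1-\dist(\cdot,Z)/\eps_k)_+$. In the annulus, $U=\psi\,(u_k-\bar u^0)$. By \eqref{eq_young} and \eqref{eq_rec2}, the quantities $\eta_k\int|e(U)|^2$ and $\sqrt{\eta_k/\eps_k}\int|e(U)|$ over $C_{\rho_2}$ have upper limits bounded independently of $\psi$. So \eqref{eq_small} gives
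$$\limsup\mathcal R\leq C\big(\delta+|Z|^{1/N}/\delta\big),$$
where $C$ depends on the energy bound. We let $|Z|\to0$, then $\delta\to0$, then $\lambda\to0$, and finally $\rho_0\to\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_conv}]
Take $\mu$ and $K$ from Corollary \ref{cor_limit}. Then $u\in H^1_{\rm loc}(\Omega\setminus K)$ and $e(u)\in L^2$. So $u$ is locally in $GSBD^2$, and $J_u\subset K$ up to an $\HH^m$-null set.

\step{Step 1. Blow-up of $u$.}
Standard density theorems give the following for $\HH^m$-a.e. $x\in K$. As $r\to0$,
$$\mu(B(x,r))=O(r^m),\qquad\int_{B(x,r)}|e(u)|^2=o(r^m).$$
If $x\notin J_u$, then $\HH^m(J_u\cap B(x,r))=o(r^m)$. If $x\in J_u$, then $J_u$ has an approximate tangent plane at $x$, normal to the jump direction. We fix such a point, and choose coordinates with $x=0$ and, if $x\in J_u$, with this normal equal to $e_N$.

Let $V=C_1$ if $0\notin J_u$. Otherwise let $V=C_1\cap\{\pm x_N>\beta\}$, for a choice of sign and of $\beta\in(0,1/4)$. For dyadic $r\to0$, Theorem \ref{thm_CCS} gives rigid motions $a_r$ such that $r^{-1/2}(u-a_r)(r\,\cdot)\to0$ in measure on $V$. Since $V$ and $V/2$ overlap,
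$$\sup_{B_r}|a_r-a_{r/2}|=o(\sqrt r).$$
Summing over the scales, we see that $|\nabla a_r|=o(r^{-1/2})$ and that $a_r(0)$ converges at the rate $o(\sqrt r)$. Hence there are vectors $c^\pm$ such that
\begin{equation}\label{eq_blow}
r^{-1/2}(u(r\,\cdot)-c^\pm)\to0\quad\text{in measure on }C_1\cap\{\pm x_N>0\}.
\end{equation}
They are equal if $0\notin J_u$. They are the two distinct traces of $u$ if $0\in J_u$.

\step{Step 2. Initialization.}
Choose $x_k\in D_k$ with $x_k\to0$. Let $r_j=2^{-j}$, and let $k_j$ grow fast enough. We rescale $(u_{k_j},v_{k_j})$ around $x_{k_j}$ by the factor $r_j$. By Step 1 and the assumption on $\eta_k$, Lemma \ref{lem_upper} applies to this sequence with the vectors $c^\pm/\sqrt{r_j}$. If $0\notin J_u$, it contradicts Proposition \ref{prop_density}. Therefore $\HH^m(K\setminus J_u)=0$.

Assume that $0\in J_u$. By Lemma \ref{lem_upper}, the positive part of the excess tends to $0$ in $C_{1/2}$ and in $C_{1/4}$. Proposition \ref{prop_flat}, applied in $C_{1/2}$, shows that the elastic energy tends to $0$ there and that the damaged zones converge to $\{x_N=0\}$. By Korn's inequality and \eqref{eq_blow}, the rescaled displacements minus $c^\pm/\sqrt{r_j}$ tend to $0$ in $H^1$ on the caps of $C_{1/4}$. So the normalized jump of $C_{1/4}$ is comparable to $|c^+-c^-|/\sqrt{r_j}$. With $r=r_j/4$ and $k=k_j$, it follows that
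$$\eta_k(1+|b|^2)\lesssim(1+|c^+-c^-|^2)\,r^\sigma\,(\eps_k/r)^{1+\sigma}.$$
Thus $C(x_k,r,e_N)$ is admissible for large $j$, and its quantity $X$ tends to $0$.

This holds for every sequence $(k_j)$ that grows fast enough. Hence there is $r_0>0$ such that, for all large $k$, the cylinder $C(x_k,r_0,e_N)$ is admissible with $X\leq\delta_0$.

\step{Step 3. Conclusion.}
Theorem \ref{thm_eps} provides functions $f_k$ that satisfy (i) in $C_{r_0/64}$. They converge uniformly to a function $f$ whose graph is $K$ in this cylinder. In what follows, constants may depend on $r_0$.

Put $p_k(x',r)=\nabla(f_k*\varphi_r)(x')$. By Theorem \ref{thm_eps}(ii), for $\eps_k\leq r\leq r'\leq2r\leq r_0/100$,
\begin{equation}\label{eq_camp}
|p_k(x',r)-p_k(x',r')|+r|\nabla p_k(x',r)|\lesssim r^\gamma+(\eps_k/r)^\gamma .
\end{equation}
Letting $k\to\infty$ shows that $f\in C^{1,\gamma}$. Summing \eqref{eq_camp} over dyadic scales gives
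$$|p_k(x',\rho_k)-p_k(x',r)|\lesssim r^\gamma+(\eps_k/\rho_k)^\gamma\qquad\text{for }\rho_k\leq r.$$
For fixed $r$, the function $p_k(\cdot,r)$ converges uniformly to $\nabla f*\varphi_r$. We obtain (ii) by letting $k\to\infty$ and then $r\to0$.

If $\rho_k=\eps_k^s$, the right-hand side of \eqref{eq_camp} is $\lesssim r^{\gamma'}$ for $r\geq\rho_k$. Hence $|p_k(\cdot,\rho_k)-p_k(\cdot,r)|\lesssim r^{\gamma'}$ and $|\nabla p_k(\cdot,r)|\lesssim r^{\gamma'-1}$ for these radii. We compare two points $x'$ and $z'$ by taking $r=\max(\rho_k,|x'-z'|)$, which gives (iii).

The cylinders so obtained are open and cover $\HH^m$-almost all of $K$. The remaining part of $K$ is thus relatively closed and $\HH^m$-null.
\end{proof}

\end{document}
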